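\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}

\title{Exponential sums over the roots of an arbitrary squarefree polynomial}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dartyge and Martin found asymptotic formulas for the sum of $\e(hr/n)$, over $n\le x$ and the roots $r$ of $f$ modulo $n$, for certain reducible polynomials $f$ of degree at most~$4$. We prove such a formula for every $f\in\Z[X]$ of degree $d\ge2$ without repeated roots: the sum equals $C(f,h)x+O(x(\log\log x)^{5d+1}/\log x)$, with an explicit constant $C(f,h)$. When $f$ is a product of any number of linear factors and at most one quadratic factor, we obtain the error term $O(x^{1-\delta})$.
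\end{abstract}

\section{Introduction}

Let $f\in\Z[X]$ have degree $d\ge2$ and no repeated complex root. For an integer $h\ne0$, put
\[
S(f,x,h)=\sum_{n\le x}\ \sum_{\substack{r\Mod n\\ f(r)\equiv0\Mod n}}\e\Big(\frac{hr}{n}\Big),
\]
where $\e(t)=\exp(2\pi it)$. These are the Weyl sums for the normalized roots $r/n$. If $f$ has $k$ irreducible factors, the number of terms has order $x(\log x)^{k-1}$.

For irreducible $f$, Hooley~\cite{H64} proved that $S(f,x,h)\ll x(\log x)^{-(d-\sqrt d)/d!+o(1)}$, and for irreducible $X^2-D$ he saved a power of~$x$~\cite{H63}. Martin and Sitar~\cite{MS} carried the first of these arguments over to reducible quadratics. Kowalski and Soundararajan~\cite{KS} placed it in a general framework, which for every $f$ saves a small power of $\log x$ in the average discrepancy of the roots modulo~$n$. Recently Lee~\cite[Lemma~2.2]{Lee} obtained a power saving for irreducible $f$ of any degree, when the moduli are restricted to products of a fixed number of primes of prescribed sizes.

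A rational root of $f$ can produce a main term of size $x$. Dartyge and Martin~\cite{DM} proved that $S(f,x,h)=C(f,h)x+O(R)$ in the following cases:
\begin{itemize}
\item $f$ is a reducible quadratic, with $R=x^{4/5+\eps}$;
\item $f=X(X^2+1)$ and $h=1$, with $R=x(\log x)^{-1+1/\sqrt2}(\log\log x)^{7/2}$;
\item $f$ is a product of $k\ge3$ linear factors, with $R=x(\log x)^{k-5}(\log\log x)^6$.
\end{itemize}
The last estimate isolates the main term only when $k\le4$.

Our first theorem, proved in Section~\ref{sec:general}, gives the asymptotic formula with no restriction on the degree or the factorization of~$f$. For each rational root $\alpha$ of $f$, write $\alpha=-b/a$ with $a\ge1$ and $(a,b)=1$, and let $\varrho_\alpha(q)$ be the number of roots modulo $q$ of the integer polynomial $f(X)/(aX+b)$. With $c_q(h)$ denoting the Ramanujan sum, define
\begin{equation}\label{eq:C}
C(f,h)=\sum_{\alpha=-b/a}\frac1a\sum_{q=1}^\infty\frac{\varrho_\alpha(q)\,c_{aq}(h)}{q^2}.
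\end{equation}

\begin{theorem}\label{thm:general}
Let $f\in\Z[X]$ have degree $d\ge2$ and no repeated root. For $x\ge16$ and $1\le|h|\le\exp((\log\log x)^2)$,
\[
S(f,x,h)=C(f,h)x+O\Big(\frac{x(\log\log x)^{5d+1}}{\log x}\Big),
\]
where the implicit constant depends only on~$f$.
\end{theorem}

\noindent For $h=1$ the constant is
\[
C(f,1)=\sum_{\alpha=-b/a}\frac{\mu(a)}a\prod_{p\nmid a}\Big(1-\frac{\varrho_\alpha(p)}{p^2}\Big),
\]
in agreement with the values found in~\cite{DM}. If $f$ has no rational root then $C(f,h)=0$. Thus, for irreducible $f$, Theorem~\ref{thm:general} replaces Hooley's exponent $(d-\sqrt d)/d!$ by~$1$. The Erd\H os--Tur\'an inequality, applied with the frequencies $h\le(\log x)^d$, gives the following consequence.

\begin{corollary}
If in addition $f$ has no rational root, then uniformly for intervals $I\subset[0,1)$,
\[
\sum_{n\le x}\ \sum_{\substack{0\le r<n\\ f(r)\equiv0\Mod n}}\Big(\mathbf 1_I\Big(\frac rn\Big)-|I|\Big)\ll\frac{x(\log\log x)^{5d+2}}{\log x}.
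\]
\end{corollary}

Our second theorem, proved in Sections~\ref{sec:short} and~\ref{sec:power}, saves a power of $x$ for a class that contains every polynomial treated in~\cite{DM}.

\begin{theorem}\label{thm:power}
Let $f\in\Z[X]$ have degree $d\ge2$ and no repeated root. Suppose that $f$ is the product of one or more linear factors and at most one irreducible quadratic factor. There is $\delta>0$, depending only on $d$, such that for every $h\ne0$,
\[
S(f,x,h)=C(f,h)x+O(x^{1-\delta}),
\]
where the implicit constant depends on $f$ and~$h$.
\end{theorem}

\noindent In particular this holds for all products of linear factors and for all reducible cubics. Our $\delta$ is very small, and for $d=2$ the exponent of~\cite{DM} is better. We do not obtain a power saving when $f$ has three or more irrational roots. The proof of Theorem~\ref{thm:general} estimates trivially the terms with $n$ prime, whose number has order $x/\log x$. Up to the power of $\log\log x$, its error term is therefore the limit of that method.

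The two proofs share only the evaluation of the main term in Section~\ref{sec:main}. For Theorem~\ref{thm:general} we follow Hooley in splitting the modulus by the Chinese remainder theorem, but we then find cancellation between different moduli. We use a collision count in the spirit of Gallagher's larger sieve~\cite{Ga}, and Karatsuba's method~\cite{Ka} for high moments of sums over reciprocals.

For Theorem~\ref{thm:power} we start, as in~\cite{DM}, from an incomplete Kloosterman sum whose modulus is a product of several variables. The $q$-analogue of van der Corput's method, due to Heath-Brown~\cite{HB} and used in~\cite{DM}, removes a factor of the modulus only if that factor is smaller than the length of the sum. We combine the shifts with dilations by small primes, which removes factors as large as the length, and we use the average over the moduli to iterate this step. The dilations are related to the amplifier of Duke, Friedlander, and Iwaniec~\cite{DFI}.

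We use the following notation. We write $\e_q(t)=\e(t/q)$. A bar over an integer denotes its inverse to the modulus in question, and an exponential containing an inverse that does not exist is taken to be~$0$. The letter $p$ denotes a prime, $\eps$ is an arbitrarily small positive number on which implicit constants may depend, and $x$ is assumed large. Auxiliary notation is local to each section.

A \emph{pair} $(n,r)$ consists of an integer $n\ge1$ and a root $r$ of $f$ modulo $n$, and $\varrho(n)$ is the number of such roots. The function $\varrho$ is multiplicative and bounded on prime powers, and $\varrho(p^\nu)\le d$ for all but finitely many~$p$ (see~\cite[Theorem~54]{Na}). Hence $\varrho(n)\ll d^{\omega(n)}\ll n^\eps$, and the same holds for each~$\varrho_\alpha$.

\section{The contribution of the rational roots}\label{sec:main}

For a rational root $\alpha=-b/a$ of $f$ and a pair $(n,r)$, put
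\[
q_\alpha(n,r)=\frac{n}{\gcd(n,ar+b)}.
\]
This quantity is multiplicative when pairs with coprime moduli are combined by the Chinese remainder theorem. Call a pair with $n\le x$ \emph{major} if $q_\alpha(n,r)\le x^{1/3}$ for some $\alpha$, and \emph{minor} otherwise. Let $S^*(x)$ be the part of $S(f,x,h)$ coming from the minor pairs.

\begin{lemma}\label{lem:major}
Uniformly in $h\ne0$, we have $S(f,x,h)=C(f,h)x+S^*(x)+O(|h|x^{2/3+\eps})$.
\end{lemma}

\begin{proof}
Fix $\alpha=-b/a$ and write $f=(aX+b)f_\alpha$. If $q_\alpha(n,r)=q$, then $n=mq$ and $ar+b=ms$ with $(s,q)=1$. Here $s$ is determined modulo $aq$, and $(s,a)=1$ because $(a,b)=1$. The condition $n\mid f(r)$ is equivalent to $q\mid f_\alpha(r)$. Consequently the pairs with $q_\alpha(n,r)=q$ correspond bijectively to the choices of a root $w$ of $f_\alpha$ modulo $q$, a reduced class $s$ modulo $aq$, and an integer $m\ge1$ with
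\[
ms\equiv aw+b\Mod{aq}.
\]
The inverse map is given by $n=mq$ and $r=(ms-b)/a$. For given $w$ and $s$ there are $x/(aq^2)+O(1)$ such $m\le x/q$.

Now $r/n=s/(aq)-b/(an)$, and omitting $b/(an)$ from all the exponentials costs $O(|h|x^\eps)$. Since $|c_{aq}(h)|\le|h|$, the pairs with $q_\alpha(n,r)\le x^{1/3}$ contribute
\[
\sum_{q\le x^{1/3}}\varrho_\alpha(q)\Big(\frac{x\,c_{aq}(h)}{aq^2}+O(q)\Big)+O(|h|x^\eps)
=\frac xa\sum_{q=1}^\infty\frac{\varrho_\alpha(q)c_{aq}(h)}{q^2}+O(|h|x^{2/3+\eps}).
\]
Finally, suppose that a pair is counted for two distinct roots $\alpha=-b/a$ and $\alpha'=-b'/a'$. Then $n$ divides the nonzero integer $q_\alpha q_{\alpha'}(a'b-ab')$, so $n\ll x^{2/3}$. There are $O(x^{2/3+\eps})$ such pairs.
\end{proof}

\section{Arbitrary polynomials (Theorem~\ref{thm:general})}\label{sec:general}

In this section implicit constants depend only on $f$. Set
\[
J=2d,\qquad K=\lceil\log\log x\rceil,\qquad y=\exp(2dK^2),\qquad z=x^{1/(40J)},
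\]
so that $|h|\le y$. By Lemma~\ref{lem:major}, it suffices to prove that $S^*(x)\ll xK^{5d+1}/\log x$.

\subsection{First step: factoring the modulus}

If $\lambda\ge0$ is multiplicative and $\lambda(p^\nu)\le A$ for all prime powers, then
\[
\sum_{m\le X}\lambda(m)\ll_A\frac X{\log X}\exp\Big(\sum_{p\le X}\frac{\lambda(p)}p\Big)\qquad(X\ge2)
\]
by~\cite[Theorem~01]{HT}. Hence for $x^{1/2}\le X\le x$ and $y\le B\le z$,
\begin{equation}\label{eq:sieve}
\sum_{\substack{m\le X\\ p\mid m\Rightarrow p\notin(y,B]}}\varrho(m)\ll\frac X{\log x}\Big(\frac{\log x\,\log y}{\log B}\Big)^d.
\end{equation}

The moduli divisible by the square of a prime exceeding $y$ contribute $O(x(\log x)^d/y)$ to $S^*(x)$. By~\eqref{eq:sieve} with $B=z$, the other moduli having at most $J$ prime factors in $(y,z]$ contribute
\[
\ll\frac{x(\log y)^d}{\log x}\Big(1+\sum_{y<p\le z}\frac dp\Big)^J\ll\frac{xK^{4d}}{\log x}.
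\]
Every remaining modulus has a unique factorization
\begin{equation}\label{eq:factor}
n=\ell pm,\qquad \ell=p_1\cdots p_J,\qquad y<p_1<\dots<p_J<p\le z,
\end{equation}
in which $m$ has no prime factor in $(y,p]$. The pair $(n,r)$ splits into pairs $(\ell,u)$, $(p,v)$, $(m,w)$, and we take $0\le w<m$. Write $r=w+m\tau$, so that $r/n=\tau/(\ell p)+w/n$. The Chinese remainder theorem gives
\begin{equation}\label{eq:phase}
\e\Big(\frac{hr}n\Big)=\e_\ell\big(h(u-w)\overline{pm}\big)\,\e_p(ht\bar\ell)+O\Big(\frac1y\Big),
\qquad t\equiv(v-w)\bar m\Mod p.
\end{equation}
The error terms sum to $O(x(\log x)^d/y)$, and we drop them.

Restrict to ranges $P_i<p_i\le2P_i$ and $B<p\le2B$, where $P_1\le\dots\le P_J\le B<z$ are of the form $2^jy$ with $j\ge0$. Put $X=x/(P_1\cdots P_JB)$. Let $\cB$ be the set of pairs $(p,v)$ with $B<p\le2B$. Let $\cM$ be the set of pairs $(m,w)$ such that $m\le X$, $m$ has no prime factor in $(y,B]$, and
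\begin{equation}\label{eq:generic}
q_\alpha(m,w)>x^{1/4}\quad\text{for every rational root }\alpha.
\end{equation}
Since $\ell p\le z^{J+1}\le x^{1/20}$, every minor pair in our ranges has $(m,w)\in\cM$. By~\eqref{eq:sieve},
\begin{equation}\label{eq:T}
\#\cB\cdot\#\cM\ll T,\qquad\text{where}\quad T=\frac{BX}{\log B\,\log x}\Big(\frac{\log x\,\log y}{\log B}\Big)^d\ge\frac{BX}{(\log x)^2}.
\end{equation}

We divide the pairs $(\ell,u)$ into families whose moduli have a small common multiple. Let
\[
M=\Big\lfloor\frac{\log x}{20J\log2B}\Big\rfloor,
\]
so that $1\le M\le\log x$ and $M\asymp\log x/\log B$. For each $i$, partition the pairs with prime modulus in $(P_i,2P_i]$ into $O(P_i/(M\log P_i))$ blocks of at most $M$ elements. Choose one block for each $i$. The corresponding \emph{grid} $\cG$ is the set of pairs $(\ell,u)$ formed from one element of each chosen block, subject to $p_1<\dots<p_J$. Then $\#\cG\le M^J$. At most $JM$ primes occur in the chosen blocks, and their product $\Pi$ satisfies
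\[
\Pi\le(2B)^{JM}\le x^{1/20}.
\]

\subsection{Two counting lemmas}

The first lemma shows that the residue $t$ in~\eqref{eq:phase} is well spread out on every large subset of~$\cM$.

\begin{lemma}\label{lem:collision}
Let $\cM'\subset\cM$. For $(p,v)\in\cB$ and $t$ modulo $p$, let $\nu(p,v,t)$ be the number of $(m,w)\in\cM'$ with $p\nmid m$ and $w+mt\equiv v\Mod p$. Then
\[
\sum_{(p,v)\in\cB}\ \sum_{t\Mod p}\nu(p,v,t)^2\ll\big(\#\cM'+BXx^{-1/4}\big)^2\log x.
\]
\end{lemma}

\begin{proof}
Suppose that $(m,w)$ and $(m',w')$ are both counted by $\nu(p,v,t)$. Put $U=m'w-mw'$ and $V=m'-m$. Eliminating $t$ gives $U\equiv Vv\Mod p$. Hence $p$ divides $\tilde f(U,V)$, where $\tilde f$ is the binary form of degree $d$ with $\tilde f(U,1)=f(U)$. This integer is $O(x^{2d})$. If it is nonzero, there are $O(\log x)$ possibilities for $(p,v,t)$.

If $\tilde f(U,V)=0$, then either $U=V=0$, in which case the two pairs are equal, or $U/V$ is a rational root $\alpha=-b/a$. In the second case $m'(aw+b)=m(aw'+b)$. Thus $q_\alpha(m,w)$ divides $m'$, and $m'$ determines $w'$. By~\eqref{eq:generic}, each $(m,w)$ has $O(Xx^{-1/4})$ partners $(m',w')$ with $\tilde f(U,V)=0$, and for each of them there are $O(B)$ triples $(p,v,t)$. The sum is therefore $\ll(\#\cM')^2\log x+\#\cM'\cdot BXx^{-1/4}$.
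\end{proof}

\begin{lemma}\label{lem:moment}
Let $\cG$ be a grid, and let $\gamma_p(\ell,u)$ be complex numbers of modulus at most $1$. Then
\[
\sum_{(p,v)\in\cB}\ \sum_{t\Mod p}\Big|\sum_{(\ell,u)\in\cG}\gamma_p(\ell,u)\,\e_p(ht\bar\ell)\Big|^{2K}\le(\log x)^{O(1)}B^2(KM)^{JK}.
\]
\end{lemma}

\begin{proof}
Expand the power and sum over $t$, noting that $p\nmid h$. The left side is at most $2B$ times the number of choices of $(p,v)\in\cB$ and $(\ell_1,u_1),\dots,(\ell_{2K},u_{2K})\in\cG$ for which $p$ divides the numerator of
\[
\xi=\frac1{\ell_1}+\dots+\frac1{\ell_K}-\frac1{\ell_{K+1}}-\dots-\frac1{\ell_{2K}}.
\]
This numerator is at most $2K\Pi\le x$ in absolute value. The number of choices with $\xi\ne0$ is therefore $O(M^{2JK}\log x)$. This is $O(BM^{JK}\log x)$, because $M^{JK}\le y\le B$.

If $\xi=0$, no prime divides exactly one of the $\ell_j$. The list of the $2JK$ prime factors of $\ell_1,\dots,\ell_{2K}$ then takes at most $JK$ distinct values, from a set of at most $JM$ primes. The number of such lists is at most $\binom{JM}{JK}(JK)^{2JK}$ if $K\le M$, and at most $(JM)^{2JK}$ if $K>M$. In both cases it is at most $(3J^2KM)^{JK}$. Each list allows at most $d^{2JK}$ choices of the roots $u_j$ and $O(B)$ choices of $(p,v)$. Since $(3J^2d^2)^{JK}=(\log x)^{O(1)}$, the lemma follows.
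\end{proof}

\subsection{The sum over a grid}

Let $S(\cG)$ be the sum of the main term of~\eqref{eq:phase} over the minor pairs of the form~\eqref{eq:factor} with $(\ell,u)\in\cG$ and $(p,v)\in\cB$. We shall prove that
\begin{equation}\label{eq:grid}
S(\cG)\ll T(KM)^d.
\end{equation}

Given $(p,v)\in\cB$ and $(m,w)\in\cM$, consider the set of $(\ell,u)\in\cG$ that occur with them in $S(\cG)$. It is empty if $p>z$ or if $m$ has a prime factor in $(y,p]$. Otherwise it is defined by the inequalities
\[
p_J<p,\qquad \ell\le\frac x{pm},\qquad q_\alpha(\ell,u)>\frac{x^{1/3}}{q_\alpha(p,v)\,q_\alpha(m,w)}\quad\text{for all }\alpha.
\]
There are at most $d+2$ of these, and each compares a fixed function on $\cG$ with a threshold. The set therefore belongs to a family $\Omega$ of subsets of $\cG$, independent of $(p,v)$ and $(m,w)$, with
\[
\#\Omega\le(M^J+1)^{d+2}\le(\log x)^{O(1)}.
\]

Split $\cM$ into at most $\Pi^2$ sets $\cM_c$, according to the residues $c$ of $(m,w)$ modulo $\Pi$. Let $\nu_c$ be the function of Lemma~\ref{lem:collision} for $\cM_c$. Every $\ell$ in the grid divides $\Pi$, so
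\[
F_c(p,t)=\max_{\mathcal H\in\Omega}\Big|\sum_{(\ell,u)\in\mathcal H}\e_\ell\big(h(u-w)\overline{pm}\big)\,\e_p(ht\bar\ell)\Big|
\]
is the same for all $(m,w)\in\cM_c$. Thus
\[
|S(\cG)|\le\sum_c\sum_{p,v,t}\nu_c(p,v,t)F_c(p,t).
\]
Apply Lemma~\ref{lem:moment} to each $\mathcal H\in\Omega$. This gives $\sum_{p,v,t}F_c^{2K}\le(\log x)^{O(1)}B^2(KM)^{2dK}$ for every~$c$. By the Cauchy--Schwarz inequality and Lemma~\ref{lem:collision},
\begin{align*}
\sum_c\sum_{p,v,t}\nu_cF_c^K&\le(\log x)^{O(1)}B(KM)^{dK}\sum_c\big(\#\cM_c+BXx^{-1/4}\big)\\
&\le(\log x)^{O(1)}BX(KM)^{dK},
\end{align*}
since $\Pi^2B\le x^{1/4}$. We also have $\sum_c\sum_{p,v,t}\nu_c\le\#\cB\cdot\#\cM$. H\"older's inequality and~\eqref{eq:T} now give
\[
S(\cG)\ll T^{1-1/K}\big((\log x)^{O(1)}\,T\,(KM)^{dK}\big)^{1/K}.
\]
Since $(\log x)^{1/K}\ll1$, this proves~\eqref{eq:grid}.

The number of grids is $O(M^{-2d}\prod_iP_i/\log P_i)$. The ranges determined by $P_1,\dots,P_J,B$ therefore contribute
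\[
\ll\frac x{\log x\,\log B\,\prod_i\log P_i}\Big(\frac{K\log x\,\log y}{M\log B}\Big)^d
\ll\frac{xK^{3d}}{\log x\,\log B\,\prod_i\log P_i}.
\]
The sum of $1/\log P$ over the numbers $P=2^jy<z$ is $O(K)$. Summing over the $J+1$ parameters gives $S^*(x)\ll xK^{3d+J+1}/\log x$, which proves Theorem~\ref{thm:general}.

\section{Short exponential sums with variable moduli}\label{sec:short}

\subsection{Rational phases}

Let $q,D\ge1$ be integers and let $G\ge1$. We denote by $\cR(q,D,G)$ the set of functions on $\Z$ of the form
\[
F=F_0\prod_{p\mid q'}F_p,
\]
where all the factors are bounded by $1$ and satisfy the following conditions:
\begin{itemize}
\item $q=gq'$, where $g\le G$ and $q'$ is squarefree and coprime to $g$;
\item $F_0$ has period $g$, and $F_p$ has period $p$;
\item for each $p\mid q'$ we have $F_p(t)=\e_p(R_p(t))$ outside at most $D$ residue classes modulo $p$, where $R_p\in\F_p(X)$ is not a polynomial and has numerator and denominator of degree at most~$D$.
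\end{itemize}
This set is closed under complex conjugation, under multiplication by constants of modulus at most $1$, and under the substitutions $t\mapsto at+b$ with $(a,q)=1$. Implicit constants in the next two lemmas may depend on $D$, $K$, and~$\eps$.

\begin{lemma}\label{lem:complete}
If $F\in\cR(q,D,G)$ and $P\subset[1,N]$ is an arithmetic progression, then
\[
\sum_{t\in P}F(t)\ll q^\eps G^{1/2}\big(Nq^{-1/2}+q^{1/2}\big).
\]
\end{lemma}

\begin{proof}
Weil's bound~\cite[(3.5.2)]{De} states that $\sum_{t\Mod p}\e_p(R(t))\ll\sqrt p$ for a nonconstant rational function $R$ of bounded degree, the poles being omitted. It applies to $R_p(X)-bX$ for every $b$. By the Chinese remainder theorem, $\sum_{t\Mod q}F(t)\e_q(-bt)\ll q^\eps(qG)^{1/2}$ for every~$b$. Fourier inversion then gives, for any interval $I\subset[1,N]$ and any real $\beta$,
\[
\sum_{t\in I}F(t)\e(\beta t)\ll q^\eps\Big(\frac Gq\Big)^{1/2}\sum_{b\Mod q}\min\Big(N,\Big\|\beta+\frac bq\Big\|^{-1}\Big)
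\ll q^{2\eps}\Big(\frac Gq\Big)^{1/2}(N+q).
\]
The indicator function of a residue class is an average of functions $\e(\beta t+\beta')$, so the same bound holds for the sum over~$P$.
\end{proof}

\begin{lemma}\label{lem:closure}
Let $F_1,\dots,F_K\in\cR(q,D,L)$, and let $n$ be an integer with $(n,q)\le L$. For all but $O(q^\eps)$ integers $j\in[0,2L)$, the function $t\mapsto F_1(t-nj)F_2(t)\cdots F_K(t)$ belongs to $\cR(q,KD,L^{K+2})$.
\end{lemma}

\begin{proof}
Let $q'_\nu$ and $R_{\nu,p}$ be the data attached to $F_\nu$. Let $q''$ be the product of the primes that divide every $q'_\nu$ and do not divide $n$. Then $q/q''\le L^{K+1}$ and $(q'',q/q'')=1$.

For $p\mid q''$, choose a finite pole $\xi_p\in\overline{\F}_p$ of $R_{1,p}$. The function
\[
R_{1,p}(X-nj)+R_{2,p}(X)+\dots+R_{K,p}(X)
\]
can be a polynomial only if $\xi_p+nj$ is a pole of some $R_{\nu,p}$ with $\nu\ge2$. This confines $j$ to at most $KD$ classes modulo~$p$. Let $g(j)$ be the product of the primes $p\mid q''$ for which $j$ lies in one of these classes. The conclusion holds whenever $g(j)\le L$. A given divisor $g>L$ of $q''$ equals $g(j)$ for at most $2(KD)^{\omega(g)}$ integers $j\in[0,2L)$. Summing over $g$, we find at most $2(KD+1)^{\omega(q)}\ll q^\eps$ exceptions.
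\end{proof}

\subsection{The dilation process}

We say that a function $\Phi$ on $(\Z/n\Z)^i$ has \emph{weight $i$} if its values have modulus $0$ or $1$ and
\[
\Phi(\bar\ell\,\by)=\Phi(\by)^{\ell^i}\qquad\text{for all $\by$ and all $\ell\ge1$ coprime to $n$}.
\]
An example is $\e_n(A(\by)\overline{B(\by)})$, where $A$ and $B$ are homogeneous polynomials with $\deg B-\deg A=i$. The property is preserved by products, by complex conjugation, and by linear substitutions.

We call a function $W(t_0,\dots,t_s)$ on $\Z^{s+1}$ \emph{$(q,D,G)$-admissible} if, for each fixed $t_1,\dots,t_s$, it is either zero or of the form $\mathbf 1_P(t_0)F(t_0)$, where $P$ is an arithmetic progression and $F\in\cR(q,D,G)$. Both $P$ and $F$ may depend arbitrarily on $t_1,\dots,t_s$.

\begin{lemma}\label{lem:dilation}
Let $s\ge0$, $D\ge1$, and $0<\kappa\le1$. There is $\delta=\delta(s,D,\kappa)\in(0,\frac12]$ with the following property. Suppose that
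\[
N=N_0\ge N_1\ge\dots\ge N_s\ge1,\qquad N^\kappa\le q\le N^{2-\kappa}.
\]
Let $W$ be $(q,D,N^\delta)$-admissible and supported in $\prod_{i=0}^s[1,N_i]$. For $1\le i\le s$, suppose that $\Phi_i(t_0,\dots,t_s)$ is, for all fixed positive $t_i,\dots,t_s$, a function of weight $i$ of $(t_0,\dots,t_{i-1})$ modulo $t_i$. Then
\[
\sum_{t_0,\dots,t_s}W\,\Phi_1\cdots\Phi_s\ll_{s,D,\kappa}N^{-\delta}N_0N_1\cdots N_s.
\]
\end{lemma}

\begin{proof}
We prove the assertion with $\Phi_i\cdots\Phi_s$ in place of $\Phi_1\cdots\Phi_s$, for all $D$ and $\kappa$, by descending induction on~$i$. For $i=s+1$ the product is empty, and Lemma~\ref{lem:complete} applied to the sum over $t_0$ gives the result with $\delta=\kappa/4$.

Let $1\le i\le s$ and $K=2^{i+1}$. Let $\delta'$ be the exponent already obtained for $i+1$ with the parameters $KD$ and $\kappa/2$. Put
\[
\gamma=\frac{\delta'}{(i+2)K},\qquad L=N^\gamma,\qquad\delta=\frac\gamma{3K},\qquad V=N_0\cdots N_s.
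\]
We may assume that $N$ is large. Write
\[
\by=(t_0,\dots,t_{i-1}),\qquad\bz=(t_i,\dots,t_s),\qquad n=t_i,\qquad\Psi=W\Phi_{i+1}\cdots\Phi_s.
\]
At most $\tau(q)N_i/L$ values of $n\le N_i$ have $(n,q)>L$, and these contribute $O(Vq^\eps/L)$. Let $\Sigma$ be the sum of $\Phi_i\Psi$ over the remaining terms.

\medskip\noindent\emph{Step 1: dilation.}
Given $\bz$ with $(n,q)\le L$, call a prime $\ell\in(L,2L]$ \emph{allowed} if it does not divide $qt_i\cdots t_s$. Only $O(1)$ primes are excluded, so $\gg L/\log L$ primes are allowed. For the other $\bz$ we regard no prime as allowed.

For an allowed $\ell$ and $\bu=(u_0,\dots,u_{i-1})\in\Z^i$, there is a unique integer vector $\bj\in[0,\ell)^i$ with $\bu\equiv n\bj\Mod\ell$. Define
\[
\pi_\ell(\bu)=\frac{\bu-n\bj}\ell.
\]
Then $\pi_\ell(\bu)\equiv\bar\ell\,\bu\Mod n$. Each $\by$ has exactly $\ell^i$ preimages, namely the vectors $\ell\by+n\bj$. If $(\by,\bz)$ is in the support of $W$, these preimages lie in $\mathcal U=\prod_{m<i}[1,4LN_m]$, because $n\le N_i\le N_m$ for $m<i$. Hence
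\[
\sum_{\by}\Phi_i(\by,\bz)\Psi(\by,\bz)=\ell^{-i}\sum_{\bu\in\mathcal U}\Phi_i(\bu,\bz)^{\ell^i}\,\Psi(\pi_\ell(\bu),\bz).
\]
Set $\psi_{\bu,\bz}(\ell)=(L/\ell)^i\Psi(\pi_\ell(\bu),\bz)$ for allowed $\ell$, and $\psi_{\bu,\bz}(\ell)=0$ for all other integers. Let $\mathbb E$ denote the mean over the integer points $(\bu,\bz)$ of the box $\mathcal U\times\prod_{m\ge i}[1,N_m]$, whose number is $\asymp L^iV$. Averaging the last identity over the allowed primes gives
\begin{equation}\label{eq:sup}
\frac{|\Sigma|}{V\log L}\ll\mathbb E\,\sup_{\beta\in\mathbb R}\Big|\frac1L\sum_\ell\psi_{\bu,\bz}(\ell)\,\e(\beta\ell^i)\Big|.
\end{equation}

\medskip\noindent\emph{Step 2: differencing.}
Let $\cC$ denote complex conjugation. For any $\psi$ supported in $(L,2L]$, Weyl differencing $i+1$ times gives
\[
\Big|\frac1L\sum_\ell\psi(\ell)\,\e(\beta\ell^i)\Big|^K\ll\frac1{L^{i+2}}\sum_{\ell\in\Z}\ \sum_{\mathbf b\in\Z^{i+1}}\ \prod_{\omega\in\{0,1\}^{i+1}}\cC^{|\omega|}\psi(\ell+\omega\cdot\mathbf b).
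\]
The right side is nonnegative and does not depend on $\beta$. There are $O(L^{i+2})$ choices of $(\ell,\mathbf b)$ with all the $\ell+\omega\cdot\mathbf b$ in $(L,2L]$, and these $K$ integers are distinct for all but $O(L^{i+1})$ of the choices. By~\eqref{eq:sup} and H\"older's inequality,
\begin{equation}\label{eq:corr}
\Big(\frac{|\Sigma|}{V\log L}\Big)^K\ll\frac1L+\max_{\ell_1,\dots,\ell_K}\Big|\mathbb E\prod_{\nu=1}^K\cC^\nu\psi_{\bu,\bz}(\ell_\nu)\Big|,
\end{equation}
where the maximum is over distinct primes in $(L,2L]$ not dividing $q$. Fix these primes. Let $\bj_\nu$ be the vector $\bj$ occurring in $\pi_{\ell_\nu}(\bu)$, and let $j_\nu$ be its first coordinate.

\medskip\noindent\emph{Step 3: the new function $W$.}
Put
\[
W^*(\bu,\bz)=\prod_{\nu=1}^K\cC^\nu W(\pi_{\ell_\nu}(\bu),\bz)
\]
if all the $\ell_\nu$ are allowed for $\bz$, and $W^*(\bu,\bz)=0$ otherwise. Fix all the coordinates of $(\bu,\bz)$ except $u_0$, and suppose that $W^*$ does not then vanish identically. Only the first coordinate of $\pi_{\ell_\nu}(\bu)$ still varies, and it equals $(u_0-nj_\nu)/\ell_\nu$. The tuples $(j_1,\dots,j_K)$ correspond bijectively to the classes of $u_0$ modulo $\ell_1\cdots\ell_K$.

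Since $\ell_\nu\nmid q$ and $N^\delta\le L$, there are $F_1,\dots,F_K\in\cR(q,D,L)$, independent of the class, such that on each class
\[
W^*(\bu,\bz)=\mathbf 1_P(u_0)\prod_{\nu=1}^KF_\nu(u_0-nj_\nu)
\]
for some arithmetic progression $P$, possibly empty, contained in that class. By Lemma~\ref{lem:closure}, for each $j_2,\dots,j_K$ the product lies in $\cR(q,KD,L^{K+2})$ for all but $O(q^\eps)$ values of $j_1$. We redefine $W^*$ to be $0$ on the exceptional classes. They form a proportion $O(q^\eps/L)$ of all classes, and $\ell_1\cdots\ell_K\le N$, so this changes the mean in~\eqref{eq:corr} by $O(q^\eps/L)$.

\medskip\noindent\emph{Step 4: the new functions $\Phi_m$.}
Split the support of $W^*$ into at most $(2L)^{iK}$ parts, according to the values of $\bj_1,\dots,\bj_K$. By Step~3, the restriction of $W^*$ to any one part is $(q,KD,L^{K+2})$-admissible. On that part, the product in~\eqref{eq:corr} is a constant of modulus at most $1$ times $W^*\Phi^*_{i+1}\cdots\Phi^*_s$, where
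\[
\Phi_m^*(\bu,t_i,\dots,t_s)=\prod_{\nu=1}^K\cC^\nu\Phi_m\big(\bar\ell_\nu(\bu-t_i\bj_\nu),t_i,\dots,t_s\big).
\]
Here the inverses are taken modulo $t_m$, and $\Phi_m^*=0$ if one of them does not exist. The vectors $\bj_\nu$ are now constant, so $\bu-t_i\bj_\nu$ is linear in $(\bu,t_i)$. Therefore $\Phi_m^*$ has weight $m$ as a function of $(\bu,t_i,\dots,t_{m-1})$ modulo~$t_m$.

The sides of the enlarged box are still in decreasing order, and the largest is $N'=4LN$. We have $N'^{\,\kappa/2}\le q\le N'^{\,2-\kappa/2}$ and $L^{K+2}\le N'^{\,\delta'}$. By the induction hypothesis, each part contributes $O(N^{-\delta'})$ to the mean. Thus
\[
\Big(\frac{|\Sigma|}{V\log L}\Big)^K\ll\frac{q^\eps}L+L^{iK}N^{-\delta'}\ll L^{-1/2}.
\]
It follows that $\Sigma\ll VN^{-\delta}$, and the induction is complete.
\end{proof}

\section{Linear factors and at most one quadratic (Theorem~\ref{thm:power})}\label{sec:power}

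In this section implicit constants may depend on $f$ and $h$. Write $f=cf_0f_1\cdots f_k$ with $c\in\Z$ and $k\ge1$. For $i\ge1$ the factor $f_i=a_iX+b_i$ has $a_i\ge1$ and $(a_i,b_i)=1$, and its root is $\alpha_i$. The factor $f_0$ is either $1$ or an irreducible quadratic $a_0X^2+b_0X+c_0$ with $a_0\ge1$. By Lemma~\ref{lem:major}, we must save a power of $x$ in $S^*(x)$.

\subsection{Parametrizing the roots}

For the quadratic factor we use Gauss's correspondence between roots and representations by binary forms, as in~\cite{H63,To,DM}.

\begin{lemma}\label{lem:gauss}
Suppose that $f_0$ is quadratic. There is a finite list of integral forms $Q=Au^2+Buv+Cv^2$ with $B\equiv b_0\Mod2$, each satisfying $Q(u,v)\asymp u^2+v^2$ for $u,v\ge0$, that has the following property. With finitely many exceptions on either side, the roots $r$ of $f_0$ to moduli $n$ coprime to $2a_0$ correspond bijectively to the triples $(Q,u,v)$ with $u,v\ge1$, $(u,v)=1$, and $(Q(u,v),2a_0)=1$. Under this correspondence,
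\[
n=Q(u,v),\qquad a_0vr+Au+B'v\equiv0\Mod n,\qquad\text{where }B'=\tfrac12(B+b_0).
\]
\end{lemma}

\begin{proof}
Let $\Delta=b_0^2-4a_0c_0$. The map $r\mapsto\beta=2a_0r+b_0$ identifies the roots modulo $n$ with the classes $\beta$ modulo $2n$ such that $\beta^2\equiv\Delta\Mod{4n}$. Choose one form $Q$ in each proper equivalence class of forms of discriminant $\Delta$, primitive or not. By Gauss's theory~\cite[Art.~86]{Sm}, the classes $\beta$ correspond bijectively to the representations $n=Q(u,v)$ with $(u,v)=1$, taken up to proper automorphs of~$Q$. Here $\beta$ is the middle coefficient of $Q(uX+u'Y,vX+v'Y)$, where $uv'-u'v=1$. Expanding gives $v\beta=2v'n-2Au-Bv$, which is the stated congruence.

The proper automorphs act on the region $Q>0$. Up to boundary rays, this action has a fundamental domain made of finitely many sectors with rational sides, on whose closures $Q$ is positive away from the origin. Indeed, the group is finite if $\Delta<0$, and if $\Delta>0$ we may take the sector between an integer vector and its image under the fundamental automorph. Subdivide these sectors into sectors spanned by bases of $\Z^2$, and move each one to the positive quadrant by a substitution in $\mathrm{SL}_2(\Z)$. The transformed forms make up the list. The exceptions come from the primitive vectors on the finitely many rays.
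\end{proof}

Let $E$ be a fixed positive integer divisible by $2h$, by the leading coefficient and the discriminant of $f$, and by every coefficient $A$ in Lemma~\ref{lem:gauss}. A prime not dividing $E$ divides at most one of $f_0(r),\dots,f_k(r)$. The modulus of a pair $(n,r)$ therefore factors uniquely as
\[
n=g\,n_0n_1\cdots n_k,\qquad n_i\mid f_i(r),
\]
where every prime factor of $g$ divides $E$, and the $n_i$ are coprime to $E$ and to each other. Conversely, such a factorization, a root of $f$ modulo $g$, and a root of $f_0$ modulo $n_0$ determine one pair $(n,r)$. When $f_0=1$ we have $n_0=1$.

With the notation of Lemma~\ref{lem:dilation}, define
\[
\delta_2=\delta\Big(k,2,\frac1{20k}\Big),\qquad\theta=\frac{\delta_2}{4k+8},\qquad\delta_1=\delta(k-1,1,\theta).
\]
Let $\eta>0$ be sufficiently small in terms of $k$ and these numbers.

There are $O(x^\eps)$ possibilities for $g$ and the root modulo $g$, and those with $g>x^\eta$ contribute $O(x^{1-\eta+\eps})$. Fix $g\le x^\eta$ and the root modulo~$g$. Restrict to ranges $M_i/2<n_i\le M_i$, where the $M_i\ge1$ are powers of $2$, and number the linear factors so that $M_1\ge\dots\ge M_k$. Let $S$ be the corresponding part of $S^*(x)$. It suffices to prove that
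\begin{equation}\label{eq:goal}
S\ll x^{1-\eta/2+\eps}.
\end{equation}
By the trivial bound we may assume that $x^{1/2}\le M_0M_1\cdots M_k\ll x$.

We have
\begin{equation}\label{eq:qalpha}
q_{\alpha_i}(n,r)=q_{\alpha_i}(g,r)\prod_{j\ne i}n_j.
\end{equation}
So when all but one of $n_0,\dots,n_k$ are fixed, the size conditions in $S$, including the requirement that the pair be minor, confine the remaining one to an interval.

We shall use reciprocity in the following form. Suppose that $n=n'm$, where $n'\mid a'r+b'$, $a'\ge1$, and $(n',a'm)=1$. Since
\[
\frac rn=\frac{(a'r+b')/n'}{a'm}-\frac{b'}{a'n},
\]
we have
\begin{equation}\label{eq:recip}
\e\Big(\frac{hr}n\Big)=\e_{a'm}\big(h(a'r+b')\overline{n'}\big)+O\Big(\frac{|b'|}n\Big).
\end{equation}
The main term depends on $r$ only modulo~$m$.

\subsection{The case $M_0\le M_1^{2-\theta}$}

This case includes all the sums that arise when $f_0=1$. Put $N=M_1$, so that $N\ge x^{1/(2k+4)}$. Apply~\eqref{eq:recip} with $n'=n_1$ and $(a',b')=(a_1,b_1)$. With a total error $O(x^\eps)$, the summand becomes
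\begin{equation}\label{eq:linphase}
\e_{a_1g}\big(h(a_1r+b_1)\,\overline{n/g}\big)\prod_{\substack{0\le i\le k\\ i\ne1}}\e_{n_i}\big(h(r-\alpha_1)\,\overline{n/n_i}\big).
\end{equation}
By numbering the roots of $f_0$ modulo each $n_0$, split $S$ into $O(x^\eps)$ sums, in each of which $n_0$ determines its root. For every $i\ne1$, the class of $h(r-\alpha_1)$ modulo $n_i$ is then determined by $n_i$, and it is invertible by the choice of~$E$.

Choose $j\ne1$ with $M_j$ maximal, and fix $q=n_j$. If $S$ is not empty, then~\eqref{eq:qalpha} gives $x^{1/3}<x^\eta M_j^k$. Hence
\[
N^\theta\le N^{1/(4k)}\le q\le N^{2-\theta}.
\]
The values of $q$ whose squarefull part exceeds $x^\eta$ contribute $O(x^{1-\eta/2+\eps})$, and we discard them. We also fix the class of $n_1$ modulo $Ea_1g$, in $O(x^\eta)$ ways. The first factor of~\eqref{eq:linphase} and the condition $(n_1,E)=1$ then no longer depend on~$n_1$.

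Let $t_0=n_1$, and let $t_1,\dots,t_{k-1}$ be the variables $n_i$ with $i\ne1,j$, in decreasing order of $M_i$. All these $M_i$ are at most $N$: if the index $0$ occurs among them, then $M_0\le M_j\le M_1$. The factor of~\eqref{eq:linphase} with modulus $t_i$ has the form $\e_{t_i}(\lambda\,\overline{t_0\cdots t_{i-1}})$, where $\lambda$ depends only on $t_i,\dots,t_{k-1}$ and the fixed data. It therefore has weight $i$, and we take it as $\Phi_i$.

As a function of $t_0$, the factor with modulus $q$ lies in $\cR(q,1,x^\eta)$. Our convention on inverses enforces the coprimality of $n_1$ with the other $n_i$. The remaining coprimality conditions do not involve $t_0$. So the factor with modulus $q$, the first factor of~\eqref{eq:linphase}, and the conditions of summation together form a $(q,1,x^\eta)$-admissible function $W$. Since $x^\eta\le N^{\delta_1}$, Lemma~\ref{lem:dilation} applies. Summing over $q$ and the other fixed data, we obtain
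\[
S\ll x^{1-\eta/2+\eps}+x^{1+\eta+\eps}N^{-\delta_1}.
\]
This gives~\eqref{eq:goal} when $\eta$ is small enough.

\subsection{The case $M_0>M_1^{2-\theta}$}

Now $M_0>1$, so $f_0$ is quadratic. Fix a form $Q$ from Lemma~\ref{lem:gauss} and write $n_0=Q(u,v)$. Then $u,v\le U$, for some $U$ with $M_0^{1/2}\le U\ll M_0^{1/2}$. Put $N=\max(U,M_1)$. We have
\begin{equation}\label{eq:Nsize}
N\ge x^{1/(2k+4)},\qquad N^2\ll M_0x^\theta.
\end{equation}
In particular $M_0$ is large, and the exceptions in Lemma~\ref{lem:gauss} do not occur.

Let $m=gn_1\cdots n_k$. Since $A\mid E$, the conditions $(u,v)=1$ and $(n_0,Em)=1$ are together equivalent to $(Q(u,v),Evm)=1$. Apply~\eqref{eq:recip} with $n'=n_0$ and $(a',b')=(a_0v,Au+B'v)$. With a total error $O(x^{1/2+\eps})$, the summand becomes
\begin{equation}\label{eq:quadphase}
\e_{a_0vm}\big(h(a_0vr+Au+B'v)\,\overline{Q(u,v)}\big).
\end{equation}
For fixed $v,n_1,\dots,n_k$, the size conditions confine $Q(u,v)$ to an interval, and hence $u$ to at most two intervals. We split the sum in two accordingly.

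The integer $v$ need not be coprime to $m$. Let $\sigma$ be the largest divisor of $vn_1\cdots n_k$ composed of primes $p$ with $p\mid E$ or $p^2\mid vn_1\cdots n_k$. It is a squarefull number times a divisor of $E$, so the terms with $\sigma>x^\eta$ contribute $O(x^{1-\eta/2+\eps})$. For the other terms write
\[
v=\sigma_0v^*,\qquad n_i=\sigma_in_i^*\quad(1\le i\le k),\qquad\sigma=\sigma_0\sigma_1\cdots\sigma_k,
\]
where $v^*n_1^*\cdots n_k^*$ is squarefree and coprime to $E\sigma$. Fix $\sigma_0,\dots,\sigma_k$ and the class of $u$ modulo $Ea_0g\sigma$. There are $O(x^{4\eta})$ choices in all.

By the Chinese remainder theorem, \eqref{eq:quadphase} is now a factor independent of $u$, of modulus at most $1$, times
\begin{equation}\label{eq:split}
\e_{v^*}\big(h\,\overline{a_0\sigma_0mu}\big)\prod_{i=1}^k\e_{n_i^*}\Big(h\big(Au+(B'+a_0\alpha_i)v\big)\,\overline{a_0v\,Q(u,v)\,m/n_i^*}\Big).
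\end{equation}
The condition $(Q(u,v),v^*n_1^*\cdots n_k^*)=1$ is enforced by our convention on inverses, and the other coprimality conditions no longer depend on~$u$.

Suppose first that $M_1\le N^{1/(10k)}$. Then $N=U\ll x^{1/2}$ and $M_1\cdots M_k\le N^{1/10}$. Fix $n_1^*,\dots,n_k^*$ and the class of $u$ modulo their product, in at most $N^{1/5}$ ways. For fixed $v^*$, only the first factor of~\eqref{eq:split} still varies with $u$, and it lies in $\cR(v^*,1,1)$. By Lemma~\ref{lem:complete}, the terms with $\sigma\le x^\eta$ contribute
\[
\ll x^{4\eta+\eps}N^{1/5}\sum_{v^*\le N}\Big(\frac N{\sqrt{v^*}}+\sqrt{v^*}\Big)\ll x^{4\eta+\eps}N^{17/10}\ll x^{17/20+4\eta+\eps},
\]
which is enough for~\eqref{eq:goal}.

Suppose finally that $M_1>N^{1/(10k)}$. Fix $q=n_1^*$. Since $q>M_1/(2x^\eta)$, we have $N^{1/(20k)}\le q\le N$. We apply Lemma~\ref{lem:dilation} with
\[
(t_0,t_1,t_2,\dots,t_k)=(u,v^*,n_2^*,\dots,n_k^*),\qquad(N_0,N_1,N_2,\dots,N_k)=(N,N,M_2,\dots,M_k).
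\]
The first factor of~\eqref{eq:split} has weight $1$ in $u$, and we take it as $\Phi_1$. For $i\ge2$, take $\Phi_i$ to be the factor with modulus $n_i^*$. In the variables $t_0,\dots,t_{i-1}$, its numerator is homogeneous of degree $1$ and its denominator is homogeneous of degree $3+(i-2)$, so it has weight~$i$.

It remains to consider the factor with modulus $q$ as a function of $u$. Modulo each $p\mid q$, its argument is the quotient of a polynomial of degree exactly $1$ by one of degree exactly $2$, because $p\nmid hA$. Such a quotient is not a polynomial, so this factor lies in $\cR(q,2,1)$. Together with the factor independent of $u$ and the conditions of summation, it forms a $(q,2,1)$-admissible function~$W$.

Lemma~\ref{lem:dilation} and~\eqref{eq:Nsize} now show that the terms with $\sigma\le x^\eta$ contribute
\[
\ll x^{4\eta}M_1\cdot N^{2-\delta_2}M_2\cdots M_k\ll x^{1+\theta+4\eta}N^{-\delta_2}\le x^{1-\theta+4\eta}.
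\]
Thus~\eqref{eq:goal} holds in every case. There are $O(x^\eps)$ sums $S$, and $\eta$ depends only on $k$, so Theorem~\ref{thm:power} follows.

\end{document}
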